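\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\ed}{\mathfrak e}
\newcommand{\aff}{\mathrm{aff}}

\title{The Sidon constant of Dirichlet polynomials beyond random signs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S(x)$ be the best constant in $\sum_{n\le x}|a_n|\le S(x)\sup_t|\sum_{n\le x}a_nn^{-it}|$. Define $\ell$ by $\ell^2=\log x\log\ell$, and put $\Theta(x)=\sqrt x\,e^{-\ell+\li(\ell)/2}$. We prove that
\[
(\log x)^{1/4-o(1)}\le S(x)/\Theta(x)\le(\log x)^{3/8+o(1)},
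\]
whereas random signs never give more than a constant times $(\log x)^{1/8}$. Random polynomials therefore miss the extremum in Bohr's problem by a power of $\log x$. We also determine, up to universal constants, the Dirichlet-Bohr radius of every set of natural numbers.
\end{abstract}

\maketitle

\section{Introduction}
\noindent Bohr's question on the gap between uniform and absolute convergence of Dirichlet series is, in quantitative form, a question about the \emph{Sidon constant} $S(x)$. This is the least number such that
\begin{equation}\label{sidon}
\sum_{n\le x}|a_n|\le S(x)\,\sup_{\re s>0}\Big|\sum_{n\le x}a_nn^{-s}\Big|
\end{equation}
for all coefficients. Work of Konyagin and Queff\'elec \cite{KQ}, de la Bret\`eche \cite{dlB}, and Defant, Frerick, Ortega-Cerd\`a, Ouna\"ies and Seip \cite{DFOOS} led to
\[
S(x)=\sqrt x\,\exp\Big(-\big(\tfrac1{\sqrt2}+o(1)\big)\sqrt{\log x\log\log x}\Big),
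\]
and Brevig \cite{Br} estimated the $o(1)$. The factor left undetermined is still $\exp((\log x)^{1/2+o(1)})$. The upper estimates lose a constant for each prime factor in a Khinchine inequality. The lower estimates come from polynomials with random signs.

Our main aim is to decide how far random signs are from being extremal. Let $S_{\rm rad}(x)$ be the best constant in \eqref{sidon} when the supremum is replaced by its average over all changes of sign $\pm a_n$. Theorem~\ref{main} shows that
\[
S(x)\ge(\log x)^{1/8-o(1)}S_{\rm rad}(x),
\]
and it locates $S(x)$ within a factor $(\log x)^{1/8+o(1)}$. We do not obtain the exact power of $\log x$.

The gain has the following source. About $(\log x)^{1/4}$ dyadic ranges of the largest prime factor contribute equally to the problem. With random signs, the suprema of the corresponding pieces add up. We construct pieces that obey a conservation law, like the Rudin--Shapiro polynomials, so that only their squares add up.

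Carando, Defant, Garc\'{\i}a, Maestre and Sevilla-Peris \cite{CDGMS} studied a relative of \eqref{sidon}. For $J\subset\mathbb N$, their \emph{Dirichlet-Bohr radius} $L(J)$ is the largest $r\le1$ such that $\sum|a_n|r^{\Omega(n)}\le\sup_{\re s>0}|\sum a_nn^{-s}|$ for all bounded Dirichlet series supported on $J$. They found its order for $J=[1,x]$ and treated several other sets. Bohr radii of further index sets are studied in \cite{DGMMM,DSS}. In Section~\ref{radii} we give the order of $L(J)$ for every $J$.

\subsection{Notations}
The letter $p$ denotes a prime, $\Omega(n)$ counts prime factors with multiplicity, and $\li$ is the logarithmic integral. We write $A\asymp B$ for $A\ll B\ll A$. The constants $c,C>0$ may change from line to line.

Put $z^{(n)}=\prod_pz_p^{v_p}$ for $n=\prod_pp^{v_p}$. By Bohr's lemma, the supremum in \eqref{sidon} is the supremum norm of $\sum a_nz^{(n)}$ on the polydisc. The norms $\|\cdot\|_r$ are taken on the torus. For a polynomial $\Phi=\sum c_\beta z^\beta$ with values in a finite dimensional Hilbert space, let $\Inf_v\Phi=\sum_{\beta_v\ge1}\|c_\beta\|^2$. We write $\Phi_\aff$ for the sum of the terms in which all $\beta_v\le1$.

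We use two classical inequalities for scalar polynomials $f=\sum c_\beta z^\beta$. The first is Weissler's inequality \cite{We,Ba}:
\begin{equation}\label{weissler}
\big\|f\big(\sqrt{r/q}\;\cdot\,\big)\big\|_q\le\|f\|_r,\qquad1\le r\le q<\infty.
\end{equation}
The second is the Bohnenblust--Hille inequality \cite{BH}: if $f$ is $k$-homogeneous, then $\|(c_\beta)\|_{2k/(k+1)}\le C_k\|f\|_\infty$.

By \eqref{weissler} and the inequalities of Minkowski and H\"older, a Hilbert space valued polynomial of degree at most $m$ satisfies
\begin{equation}\label{hyper}
\|\Phi\|_4\le2^{m/2}\|\Phi\|_2,\qquad\|\Phi\|_2\le2^m\|\Phi\|_1 .
\end{equation}
By the central limit theorem, \eqref{hyper} also holds when some of the variables are standard complex Gaussians.

\section{Main result}
\noindent For large $x$, let $\ell>e$ be the solution of $\ell^2=\log x\log\ell$, and put
\[
\Theta(x)=\sqrt x\,\exp\big(-\ell+\tfrac12\li\ell\big).
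\]
Note that $\ell\sim\sqrt{\frac12\log x\log\log x}$.

\begin{theorem}\label{main}
For every $\varepsilon>0$ and all large $x$,
\[
\frac{(\log x)^{1/4}}{(\log\log x)^{5/4}}\ \ll\ \frac{S(x)}{\Theta(x)}\ \ll_\varepsilon\ (\log x)^{3/8+\varepsilon},
\qquad\text{whereas}\qquad
\frac{S_{\rm rad}(x)}{\Theta(x)}\ll(\log x)^{1/8}.
\]
\end{theorem}

\subsection{Reduction to Euler products}
We count integers by the saddle point method, in the spirit of \cite{HT}. To a large parameter $\lambda$ we attach
\begin{equation}\label{param}
u=\frac{\lambda}{\log\lambda},\qquad\alpha=1-\frac1u,\qquad\sigma=\lambda\sqrt u,\qquad Z(\mathcal P)=\prod_{p\in\mathcal P}(1-p^{-\alpha})^{-1}.
\end{equation}
We write $Z_t=Z(\{p\le e^t\})$.

\begin{lemma}\label{count}
\begin{enumerate}
\item For $1\le t\le2\lambda$,
\[
\sum_{p\le e^t}p^{-\alpha}=\log t+\int_0^{t/u}\frac{e^v-1}{v}\,dv+O(1).
\]
In particular, $Z_t\asymp u\,e^{\li\lambda+t-\lambda}$ for $\lambda\le t\le\lambda+\sqrt u$.
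\item Let $w\ge0$ be completely multiplicative, with $w(p)=1$ for $\lambda-2u<\log p\le\lambda-u$ and $Z_w=\sum w(n)n^{-\alpha}<\infty$. Then for all $X>0$,
\[
\sum_{X\le n\le eX}w(n)n^{-\alpha}\ll\frac{Z_w}\sigma,\qquad\sum_{n\le X}w(n)\ll\frac{X^\alpha Z_w}\sigma .
\]
\item There is an absolute constant $B$ with the following property. Let $\{p\le e^\lambda\}\subset\mathcal P\subset\{p\le e^{\lambda+\sqrt u}\}$ and $|\log X-\lambda u|\le20\sigma$. Then the sum of $n^{-\alpha}$ over the $n\in[e^{-B}X,X]$ composed of primes in $\mathcal P$ is $\gg Z(\mathcal P)/\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the prime number theorem with the classical error term. For the second assertion, use that the integral equals $\li\lambda-\log\log\lambda+O(1)$ at $t=\lambda$, and that $e^{t/u}/t=1+O(u^{-1/2})$ in the stated range.

For (2), choose $n$ with probability $w(n)n^{-\alpha}/Z_w$. The exponents of the primes are independent geometric variables. For $|y|\le1$, the characteristic function $\chi$ of $\log n$ therefore satisfies
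\[
|\chi(y)|\le\exp\Big(-\tfrac12\sum_{\lambda-2u<\log p\le\lambda-u}\frac{1-\cos(y\log p)}{p^\alpha}\Big)
\ll\exp\Big(-c\int_{\lambda-2u}^{\lambda-u}(1-\cos yt)\,dt\Big).
\]
This is $\ll e^{-c\sigma^2y^2}$ if $|y|\le1/\lambda$, and $\ll e^{-cu/\log^2\lambda}$ otherwise. So $\int_{-1}^1|\chi|\ll1/\sigma$, and Esseen's concentration inequality gives the first estimate. The second follows by summing a geometric series.

For (3), take $w(p)=1_{\mathcal P}(p)$. Then $\log n$ has mean $a=\lambda u+O(\sigma)$ and variance $b^2\asymp\sigma^2$. The third absolute moments of its independent summands add up to $O(\lambda\sigma^2)=o(\sigma^3)$, so $\log n$ is asymptotically normal. Let
\[
F(t)=\Big(\frac{\sin(t/4)}{t/4}\Big)^4\Big(1-\frac{4t^2}{B^2}\Big),
\]
with $B$ so large that $\int F>0$. Then $F\le1_{[-B/2,B/2]}$, and the spectrum of $F$ lies in $[-1,1]$. Fourier inversion and the bounds for $\chi$ give, uniformly in $t$,
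\[
b\,\E F(\log n-t)=(2\pi)^{-1/2}e^{-(t-a)^2/2b^2}\int F+o(1).
\]
Take $t=\log X-B/2$.
\end{proof}

The function $\Theta$ arises by optimizing $\lambda$. Put
\[
E(\lambda)=\frac{\log x\log\lambda}{\lambda}+\lambda-\li\lambda .
\]
By Lemma~\ref{count}(1),
\begin{equation}\label{size}
\frac{x^\alpha Z_t\,e^{-\alpha t}}{\sigma}\asymp\sqrt u\;x\,e^{-E(\lambda)}\qquad(\lambda\le t\le\lambda+\sqrt u).
\end{equation}
The derivative $E'(\lambda)=(1-1/\log\lambda)(1-\lambda^{-2}\log x\log\lambda)$ has the sign of $\lambda-\ell$. Its modulus is at least $\frac12|1-\ell/\lambda|$ when $\lambda\ge e^2$. Hence
\begin{equation}\label{saddle}
xe^{-E(\ell)}=\Theta(x)^2,\qquad E(\lambda)\ge E(\ell)+\frac{(\lambda-\ell)^2}{4\max(\lambda,\ell)}.
\end{equation}

\subsection{The construction}\label{constr}
In this subsection $\lambda=\ell$, so that $\log x=\ell u$. Put
\[
\delta=\lceil\ell\rceil^{-2},\quad g=\lceil10\log\ell\rceil,\quad K=10g,\quad G=\lfloor\sqrt u/K\rfloor,\quad t_j=\lceil\ell\rceil+2gj .
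\]
For $t\in\delta\mathbb Z$, let $I_t$ be the set of primes with $t<\log p\le t+\delta$. If $t=\ell+O(u)$, then $|I_t|\sim\delta e^t/t\asymp\delta e^{\alpha t}$.

For $1\le j\le G$, the \emph{$j$-th block} is $T_j=\delta\mathbb Z\cap[t_j-g,t_j)$. The primes in the sets $I_t$, $t\in T_j$, are its \emph{block primes}. Fix a power of two $R\in[e^{\ell-2u},2e^{\ell-2u})$. For $t$ in a block, put $M_t=\lfloor|I_t|/R\rfloor\ge e^u$. Choose $C_t\subset I_t$ with $RM_t$ elements, and let
\[
\theta_t=|C_t|e^{-\alpha t}=(1+O(\delta))\sum_{p\in I_t}p^{-\alpha}\sim\delta .
\]

We first define a random integer. Its block primes have essentially their natural distribution, but its size is almost deterministic.

Declare each $t$ in the blocks \emph{occupied} with probability $\theta_t$, independently, and for each occupied $t$ pick a uniform prime in $C_t$. A block is \emph{regular} if it has between $1$ and $K$ occupied points. The expected number of occupied points is $\sim g$. By Chernoff's bound, all blocks are regular with probability $1-o(1)$.

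Next we add \emph{padding primes}. Let $\Pi=\delta\mathbb Z\cap[\ell-12u,\ell-7u]$. For each $t\in\Pi$ fix disjoint \emph{cells}
\[
B_{t,j,h,l}\subset I_t\qquad(j\le G,\ h\le K,\ l\le10),
\]
whose cardinalities are powers of two and are $\gg|I_t|/(GK)$. Fix $\tau\in\delta\mathbb Z$ within $\delta$ of $10\ell-90u$. For a regular block $j$ and each $h\le K$, proceed independently as follows.
\begin{itemize}
\item If the block has an $h$-th occupied point $t$, choose $(s_1,\dots,s_9)\in\Pi^9$ uniformly subject to $\sum s_l=\tau-t$.
\item Otherwise choose $(s_1,\dots,s_{10})\in\Pi^{10}$ uniformly subject to $\sum s_l=\tau$.
\end{itemize}
We call $(s_l)$ the \emph{pattern} of $(j,h)$. For each $l$ we then pick a uniform prime in $B_{s_l,j,h,l}$.

Let $Q_j(d)$ be the probability that the first $j$ blocks are regular and that the product of all primes picked for them is $d$. Such a $d$ is squarefree and determines all the choices made for these blocks. Since $10GK\delta\le1$, it satisfies
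\begin{equation}\label{dsize}
jK\tau\le\log d\le jK\tau+1.
\end{equation}
Write $d=d_0d_1$, where $d_0$ is the product of the block primes. Let $\mathcal B_j$ be the set of all block primes of the first $j$ blocks. Since $\delta GK\le1$, the marginal law of $d_0$ satisfies
\begin{equation}\label{top}
Q_j(d_0)=\prod_{t\text{ occupied}}e^{-\alpha t}\prod_{t\text{ unoccupied}}(1-\theta_t)\ll\frac{d_0^{-\alpha}}{Z(\mathcal B_j)}.
\end{equation}
The next lemma will show that the padding goes unnoticed among the prime factors of a typical integer.

\begin{lemma}\label{gcd}
Given $d_0$, let $d_1,d_1'$ be independent paddings. Then $\E\gcd(d_1,d_1')^\alpha\ll1$.
\end{lemma}

\begin{proof}
Fix $d_1$. The cells are disjoint, so the expectation factors over the pairs $(j,h)$. Consider one pair, with pattern length $k\in\{9,10\}$. The prescribed mean of the $s_l$ is at distance at least $u$ from the ends of $\Pi$. Hence there are $\asymp(u/\delta)^{k-1}$ patterns, and any $i<k$ coordinates take given values with probability $\ll(\delta/u)^i$. Given the pattern, a particular prime $p$ is picked with probability $\ll GKp^{-\alpha}/\delta$.

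Sum over the possible sets of coordinates on which $d_1'$ agrees with $d_1$. The factor is then at most
\[
1+C\sum_{i=1}^{k-1}\Big(\frac{GK}u\Big)^i+C\,\frac u\delta\Big(\frac{GK}u\Big)^k\le1+\frac C{\sqrt u}.
\]
There are at most $GK\le\sqrt u$ factors.
\end{proof}

We now realize all the laws $Q_j$ at once, by polynomials that obey a conservation law.

\begin{proposition}\label{network}
There are polynomials $Y_j=\sum_dY_{j,d}\,z^{(d)}$, $1\le j\le G$, with values in $\C^{D_j}$, where $D_j\asymp Ke^{\alpha t_j}/G$, such that:
\begin{enumerate}
\item $\sum_j\|Y_j(z)\|^2\le1$ on the polydisc;
\item $Y_{j,d}=0$ unless $Q_j(d)>0$;
\item $\|Y_{j,d}\|^2\ge Q_j(d)/(3G)$ for all $d$ in a set $\mathcal G_j$ of $Q_j$-measure $1-o(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a graph.} Take a source $o$, sinks $1,\dots,G$, and nodes $(t,h)$ with $t$ in a block and $h\le K$. The node $(t,h)$ stands for ``$t$ is the $h$-th occupied point of its block''. Put
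\[
P(t,t')=\theta_{t'}\prod_{t<t''<t'}(1-\theta_{t''}),
\]
where $t''$ runs over points of blocks. Join $o$ to each $(t',1)$, $t'\in T_1$, with weight $P(t_0,t')$. From $(t,h)$, $t\in T_j$, draw the following edges:
\begin{itemize}
\item to $(t',h+1)$, where $t<t'\in T_j$ and $h<K$, with weight $P(t,t')$;
\item to $(t',1)$, where $t'\in T_{j+1}$ and $j<G$, with weight $(1-1/G)P(t,t')$;
\item to the sink $j$, with weight $G^{-1}\prod_{t<t''\in T_j}(1-\theta_{t''})$.
\end{itemize}
Split each edge of the first kind into parallel edges, labelled by the possible patterns of $(j,h)$. Split each edge of the other two kinds according to the patterns of $(j,h),\dots,(j,K)$, with $t$ as the last occupied point. Divide the weight according to the probabilities of the labels.

Call the resulting weights $q_\ed$. Their sum over the edges leaving a vertex is at most $1$, and $q_\ed\ge\exp(-C\log^2\ell)$.

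Let $\kappa_t=e^{\alpha t}/R$. Give the node $(t,h)$ the \emph{capacity} $M_t=\theta_t\kappa_t$. Give the source the capacity $\lfloor\kappa_{t_0}\rfloor$, and the sink $j$ the capacity $\lceil K\kappa_{t_j}/G\rceil$. If $\ed$ leaves a vertex of capacity $M$, put $r_\ed=\lfloor q_\ed M\rfloor\ge e^{u/2}$.

At each vertex, the outgoing $r_\ed$ add up to at most the capacity. The same holds for the incoming $r_\ed$. Indeed, at $(t',h+1)$ their sum is at most
\[
\theta_{t'}\kappa_{t'}\sum_{t<t'}\theta_t\prod_{t<t''<t'}(1-\theta_{t''})\le M_{t'}.
\]
In the same way, at $(t',1)$ with $t'\in T_{j+1}$, $j\ge0$, the sum is at most $K\theta_{t'}\kappa_{t_j}\le M_{t'}/2$. At the sink $j$ it is at most $K\kappa_{t_j}/G$. These bounds also show that $r_\ed\le M_{t'}/2$ for each edge into a node $(t',\cdot)$.

\emph{Step 2: operators.} To a vertex of capacity $M$ attach the space $\C^R\otimes\C^M$. At the node $(t,h)$, index its standard basis by $C_t$. Let $(f_a)$ be the orthonormal basis of characters of $\C^M=\ell_2(\mathbb Z/M)$.

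At each vertex, allot disjoint intervals of $r_\ed$ frequencies to the outgoing edges, and separately to the incoming edges. If $\ed$ has received intervals starting at $a$ and $a'$, define the partial isometry $W_\ed:\C^M\to\C^{M'}$ by
\[
W_\ed f_{a+k}=e^{\pi ik^2/r}f'_{a'+k}\qquad(0\le k<r=r_\ed),
\]
with $W_\ed=0$ on the other characters. In the standard bases, its columns have squared norm $r/M$, and
\[
|W_\ed(y',y)|^2=\frac{r}{MM'}\;\xi\Big(\frac{y'}{M'}-\frac yM\Big),\qquad\xi(v)=\frac1r\Big|\sum_{k<r}e^{\pi ik^2/r+2\pi ikv}\Big|^2 .
\]
As Littlewood observed \cite{Li}, $\xi$ is nearly constant. For $0<k<r$ and $k'=\min(k,r-k)$ we have
\[
r|\hat\xi(k)|=\frac{|\sin(\pi k'^2/r)|}{\sin(\pi k'/r)}\ll\min(k',r/k'),
\]
so $\int_0^1(\xi-1)^2\ll r^{-1/2}$. If $M'\ge2r$, this integral equals the average over $y'$, for every $y$.

Write $\C^R=(\C^2)^{\otimes b_0}$, and let $H$ be the unitary $2\times2$ Hadamard matrix. A cell $B$ has $2^b\le R$ elements. Index the basis of the first $b$ tensor factors by $B$, and put $U_B(z)=\big(H^{\otimes b}\diag(z_p)_{p\in B}\big)\otimes\mathrm{id}$. If the label of $\ed$ designates the cells $B_1,\dots,B_k$ (none for edges from the source), let
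\[
U_\ed(z)=U_{B_k}(z)\cdots U_{B_1}(z)H^{\otimes b_0},\qquad N_\ed=|B_1|\cdots|B_k| .
\]
This is a contraction on the polydisc. The coefficient of $z_{p_1}\cdots z_{p_k}$, $p_l\in B_l$, is a tensor product of matrices $HP_1HP_2\cdots H$, where the $P_i$ are coordinate projections of $\C^2$. Hence all its entries have squared modulus $1/(RN_\ed)$.

The graph is acyclic. Let $y_o$ be a standard basis vector. Define recursively, for nodes $v=(t,h)$ and for sinks $j$,
\[
y_v=\diag(z_p)_{p\in C_t}\sum_{\ed:v'\to v}(U_\ed(z)\otimes W_\ed)y_{v'},\qquad Y_j=\sum_{\ed:v'\to j}(U_\ed(z)\otimes W_\ed)y_{v'} .
\]
The $W_\ed$ leaving a vertex have orthogonal initial spaces, and those entering a vertex have orthogonal ranges. Summing over the nodes $v$, we obtain
\[
\sum_v\|y_v\|^2+\sum_j\|Y_j\|^2\le\|y_o\|^2+\sum_v\|y_v\|^2 .
\]
This is (1).

\emph{Step 3: coefficients.} A term of $Y_j$ consists of a path from $o$ to $j$, a prime at each of its nodes, and a prime in each designated cell. These data correspond bijectively to the $d$ with $Q_j(d)>0$, which proves (2).

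An edge into $(t',\cdot)$ contributes the factor $\xi\,(r_\ed/M)/(|C_{t'}|N_\ed)$ to $\|Y_{j,d}\|^2$. The last edge contributes $(r_\ed/M)/N_\ed$. A path has at most $\sqrt u+1$ edges, and $r_\ed/M=(1+O(e^{-u/2}))q_\ed$. Therefore
\[
\|Y_{j,d}\|^2=(1+o(1))\,\frac1G\Big(1-\frac1G\Big)^{j-1}Q_j(d)\prod\xi .
\]
Under $Q_j$, given the path, the primes at the nodes are independent and uniform. By Chebyshev's inequality, each factor $\xi$ is within $1/\ell$ of $1$ outside a set of probability $O(\ell^2e^{-u/4})$. Since $(1-1/G)^{G-1}\ge1/e$, part (3) follows.
\end{proof}

\subsection{The tool}
The upper estimate needs a Khinchine inequality without the loss $2^m$ of \eqref{hyper}. We pass to Gaussian variables by Lindeberg's method, as in \cite{MOO}. We then multiply F\"ollmer's drift \cite{Fo,Le} by a complex parameter and apply the three circles theorem in that parameter.

\begin{proposition}\label{tool}
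There is an absolute constant $C$ with the following property. Let $\Phi$ be a Hilbert space valued polynomial on $\C^N$ of degree at most $m$, where $m\ge1$. Suppose that $\|\Phi\|_1\le1$, that $\|\Phi\|_\infty\le A$ with $A\ge1$, and that $\Inf_v\Phi\le\iota\le C^{-m}$ for all $v$. Then
\[
\log\|\Phi_\aff\|_2\le C+C\,\frac{\log A+m\log\log(16N)}{\log(1/\iota)} .
\]
\end{proposition}

\begin{proof}
By \eqref{hyper}, $\sum_v\Inf_v\Phi\le m4^m$. Put $\Psi=(1,\Phi_\aff)$, and let $\gamma$ be a standard complex Gaussian vector. We first show that
\begin{equation}\label{lind}
\E\|\Psi(\gamma)\|\le3 .
\end{equation}
The function $\psi(y)=(1+\|y\|^2)^{1/2}$ is convex and has bounded third derivative. One variable at a time, replace $a+\sum_{k\ge1}b_kz_v^k$ by $a+b_1\gamma_v$, and expand $\psi$ at $a$. The first order terms have mean zero. The Hessian is a real quadratic form $q\ge0$, and
\[
\E\,q\Big(\sum_kb_kz_v^k\Big)=\tfrac12\sum_k\big(q(b_k)+q(ib_k)\big)\ge\E\,q(b_1\gamma_v).
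\]
By \eqref{hyper}, the remainders add up to
\[
O\Big(2^{3m/2}\sum_v(\Inf_v\Phi)^{3/2}\Big)=O\big(m2^{7m/2}\iota^{1/2}\big),
\]
which is at most $1$. Since $\E\psi(\Phi)\le2$, we get \eqref{lind}.

Let $W_t$ be a Brownian motion in $\C^N$ with $W_1$ distributed as $\gamma$. Put
\[
F(t,w)=\E\|\Psi(w+\sqrt{1-t}\,\gamma)\|^2\ge1,\qquad F_0=F(0,0)=1+\|\Phi_\aff\|_2^2,
\]
and let $a_t=\bar\partial\log F(t,W_t)$. Let $\mathbb Q$ be the probability with density $\|\Psi(W_1)\|^2/F_0$. By Girsanov's theorem, $W_t=B_t+\int_0^ta_s\,ds$, where $B$ is a $\mathbb Q$-Brownian motion. All integrands here and below have polynomial growth, so the stochastic integrals are martingales. Put
\[
U=\int_0^1a_t\,dt,\qquad D=\E_{\mathbb Q}\int_0^1\|a_t\|^2dt,\qquad h(\zeta)=\E_{\mathbb Q}\log\|\Psi(B_1+\zeta U)\| .
\]
The function $h$ is continuous and subharmonic on $\C$. We estimate it in three places.

First, by It\^o's formula, $\log F(t,W_t)$ has $\mathbb Q$-drift $\|a_t\|^2$. Hence
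\[
h(1)=\tfrac12\log F_0+\tfrac12D .
\]

Second, put $F_1(t,w)=\E\|\Psi(w+\sqrt{1-t}\,\gamma)\|$ and $b=\bar\partial\log F_1$. Along $B_t+\zeta\int_0^ta_s\,ds$, the drift of $\log F_1$ is $2\re\langle\zeta a_t,b\rangle-\|b\|^2\le|\zeta|^2\|a_t\|^2$. Together with \eqref{lind}, this gives
\[
h(\zeta)\le\log3+\tfrac14D\qquad(|\zeta|=\tfrac12).
\]

Third, let $F^v$ be defined like $F$, with $\partial_v\Psi$ in place of $\Psi$. By the Cauchy--Schwarz inequality, $|a_{t,v}|^2\le F^v/F$ at $(t,W_t)$. Another application of it, followed by \eqref{hyper}, gives
\[
\E_{\mathbb Q}\|a_t\|_\infty\le\big(\E\max_vF^v(t,W_t)\big)^{1/2}\le\Big(\sum_v\E\|\partial_v\Psi(\gamma)\|^4\Big)^{1/4}\le(m16^m\iota)^{1/4}\le\iota^{1/8}.
\]
Integrating $\Phi$ against the Riesz product $\prod_v(1+2\re(w_v\bar z_v))$ shows that $\|\Phi_\aff(w)\|\le A$ for $\|w\|_\infty\le\frac12$. Hence $\|\Psi(w)\|\le2A(1+2\|w\|_\infty)^m$ for all $w$. Since $\E_{\mathbb Q}\|B_1\|_\infty\ll\sqrt{\log2N}$, Jensen's inequality yields
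\[
h(\zeta)\le\log A+Cm\log\log(16N)\qquad(|\zeta|=\iota^{-1/8}).
\]

Put $\vartheta=\log2/\log(2\iota^{-1/8})$. The three circles theorem now gives
\[
\tfrac12\log F_0+\tfrac12D\le\log3+\tfrac14D+\vartheta\big(\log A+Cm\log\log(16N)\big).
\]
Since $0\le D<\infty$, the proposition follows.
\end{proof}

We apply this to Dirichlet polynomials. Fix an integer $k\ge2$ and put $r=2k/(k+1)$. We keep the notation \eqref{param}. Let $\omega(n)$ be the number of prime factors of $n$ in $(e^\lambda,e^{\lambda+1}]$, counted with multiplicity.

\begin{lemma}\label{row}
Let $\lambda\ge\lambda_0(k)$. Let $\varphi=\sum_{n\le X}c_nz^{(n)}$ involve only primes $p\le e^{\lambda+1}$, and suppose $\|\varphi\|_\infty\le1$. Then
\[
\sum_n2^{\omega(n)}|c_n|\ll_k\lambda^{2/k}\Big(\frac{X^\alpha Z_\lambda}\sigma\Big)^{1/2}\big(\|\varphi\|_r+e^{-3k\lambda}\big).
\]
\end{lemma}

\begin{proof}
Put $y=\exp(u\log\log\lambda)$ and $\eta=\|\varphi\|_r+e^{-3k\lambda}$. Write $n=n_0n_1$, where $n_0$ collects the primes $p\le y$. Define an $\ell_2$-valued polynomial by
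\[
\Phi=\eta^{-1}\sum_{n_1}\Big((r/2)^{\Omega(n_0)/2}c_{n_0n_1}\Big)_{n_0}z^{(n_1)} .
\]
Applying \eqref{weissler} in the variables $p\le y$ gives $\|\Phi\|_1\le1$ and $\|\Phi\|_\infty\le e^{3k\lambda}$.

Let $w(n)=(1+1/k)^{\Omega(n_0)}4^{\omega(n)}$ if all prime factors of $n$ are at most $e^{\lambda+1}$, and $w(n)=0$ otherwise. By Lemma~\ref{count}(1),
\[
\sum_{p\le y}p^{-\alpha}\le2\log\lambda+O(1),\qquad\sum_{p\le e^{\lambda+1}}p^{-\alpha}\ll u .
\]
In particular, $Z_w\ll\lambda^{2/k}Z_\lambda$. For a set $\mathcal E$ of values of $n_1$, let $\Phi_{\mathcal E}$ be the corresponding part of $\Phi$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\sum_{n_1\in\mathcal E}2^{\omega(n)}|c_n|\le\eta\,\|\Phi_{\mathcal E}\|_2\Big(\sum_{n\le X,\ n_1\in\mathcal E}w(n)\Big)^{1/2}.
\end{equation}
We use this for three kinds of $n_1$. For the first two we insert the factor $(X/n)^\alpha\ge1$ in the last sum.

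\emph{Large degree.} The $i$-homogeneous part of $\Phi$ has $L_2$ norm at most $2^i$. Also $\sum_{\Omega(n_1)=i}w(n)n^{-\alpha}\le16^{-i}e^{Cu}Z_w$. So for a suitable integer $m\asymp u$, the terms with $\Omega(n_1)>m$ contribute at most $\eta e^{-u}(X^\alpha Z_w)^{1/2}$.

Let $\Phi'$ be the de la Vall\'ee Poussin mean, with respect to the total degree, that agrees with $\Phi$ up to degree $m$ and has degree at most $2m$. Its $L_1$ and $L_\infty$ norms are at most three times those of $\Phi$, and $\|\Phi'\|_2\le e^{Cu}$.

\emph{Heavy or repeated primes.} Call $p$ heavy if $\Inf_p\Phi'>y^{-1/2}$. There are at most $e^{Cu}y^{1/2}$ heavy primes. Consider the $n$ for which $n_1$ has a heavy or a repeated prime factor. The sum of $w(n)n^{-\alpha}$ over them is
\[
\ll Z_w\big(e^{Cu}y^{1/2-\alpha}+y^{1-2\alpha}\big).
\]
Since $(\log y)/u\to\infty$, those with $\Omega(n_1)\le m$ also contribute at most $\eta e^{-u}(X^\alpha Z_w)^{1/2}$.

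\emph{The rest.} Set the heavy variables of $\Phi'/3$ equal to zero. This increases neither the norms nor the influences. Proposition~\ref{tool}, with $\iota=y^{-1/2}$ and $N\le e^{\lambda+1}$, shows that the remaining set $\mathcal E$ satisfies
\[
\log\|\Phi_{\mathcal E}\|_2\le C+C\,\frac{k\lambda+u\log\lambda}{u\log\log\lambda}=o(\log\lambda).
\]
We conclude by \eqref{cs} and Lemma~\ref{count}(2).
\end{proof}

\subsection{Proofs}

\begin{proof}[Proof of the lower estimate in Theorem~\ref{main}]
We use the notation of Subsection~\ref{constr}. Let $\mathcal P_j$ be the set of primes $p\le e^{t_j}$ outside $\mathcal B_j$. All of them are at most $e^{t_j-g}$. Put $X_j=xe^{-jK\tau-1}$.

Let $P_j$ be the probability proportional to $m^{-\alpha}$ on the integers $m\in[e^{-B}X_j,X_j]$ composed of primes in $\mathcal P_j$. Since $jK\tau\le10\sigma$, parts (2) and (3) of Lemma~\ref{count} give
\begin{equation}\label{Pj}
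P_j(m)\ll\frac{\sigma\,m^{-\alpha}}{Z(\mathcal P_j)},\qquad P_j\{m:\ q\mid m\}\ll q^{-\alpha}\quad(q\in\mathbb N).
\end{equation}
Let the $\epsilon_{j,m}$ be independent uniform vectors in $\{\pm D_j^{-1/2}\}^{D_j}$. Using the bilinear dot product, define
\[
V_j=\sum_m\sqrt{P_j(m)}\,\epsilon_{j,m}z^{(m)},\qquad f=\sum_{j\le G}V_j\cdot Y_j=\sum_na_nz^{(n)} .
\]
By \eqref{dsize}, only integers $n\in[e^{-B-1}x,x]$ occur.

\emph{The supremum.} For $z$ on the torus and a unit vector $y$, Hoeffding's inequality gives
\[
\mathbb P(|V_j(z)\cdot y|>v)\le4e^{-D_jv^2/4}.
\]
The degree of $V_j$ is $O(\log x)$. By Bernstein's inequality and a net on the sphere, $\|V_j\|_\infty$ is at most $4$ times the maximum of $|V_j(z)\cdot y|$ over a fixed set of $\exp(C(D_j+|\mathcal P_j|\log\log x))$ pairs $(z,y)$. Now $|\mathcal P_j|\le e^{t_j}\ell^{-10}$, while $D_j\gg e^{t_j}\ell^{-2}$. A union bound therefore gives $\E\|V_j\|_\infty^2\ll1$. By Proposition~\ref{network}(1),
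\begin{equation}\label{sup}
\E\|f\|_\infty\le\E\Big(\sum_j\|V_j\|_\infty^2\Big)^{1/2}\ll\sqrt G .
\end{equation}

\emph{The coefficients.} If $n$ occurs in $V_j\cdot Y_j$, then its largest prime factor belongs to the $j$-th block. So different $j$ give disjoint sets of integers. Put
\[
\mu_j(n)=\sum_{dm=n,\ d\in\mathcal G_j}Q_j(d)P_j(m).
\]
This measure has mass $1-o(1)$. Khinchine's inequality and Proposition~\ref{network}(3) give
\begin{equation}\label{kh}
\E|a_n|\gg\big(\mu_j(n)/(GD_j)\big)^{1/2}.
\end{equation}
The integer $n$ determines $d_0$. By \eqref{top} and \eqref{Pj},
\[
\mu_j(n)\ll\frac{\sigma}{x^\alpha Z_{t_j}}\,\Delta(n),\qquad\text{where}\quad\Delta(n)=\sum_{d_1'\mid n}Q_j(d_1'\,|\,d_0)\,(d_1')^\alpha .
\]
A padding $d_1'$ divides $n=d_0d_1m$ exactly when $d_1'/\gcd(d_1,d_1')$ divides $m$. So \eqref{Pj} and Lemma~\ref{gcd} give
\[
\sum_n\mu_j(n)\Delta(n)\ll\max_{d_0}\E\gcd(d_1,d_1')^\alpha\ll1 .
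\]
By Markov's inequality, $\mu_j(n)\ll\sigma/(x^\alpha Z_{t_j})$ on a set of $\mu_j$-measure at least $\frac12$. Hence $\sum_n\sqrt{\mu_j(n)}\gg(x^\alpha Z_{t_j}/\sigma)^{1/2}$.

Since $GD_j\asymp Ke^{\alpha t_j}$, we obtain from \eqref{kh}, \eqref{size} and \eqref{saddle} that
\[
\E\sum_n|a_n|\gg G\,\Theta(x)\big(\sqrt u/K\big)^{1/2}.
\]
Comparison with \eqref{sup} gives $S(x)\gg\Theta(x)\sqrt u/K$. Finally, $u\asymp(\log x/\log\log x)^{1/2}$ and $K\asymp\log\log x$.
\end{proof}

\begin{proof}[Proof of the upper estimate in Theorem~\ref{main}]
Fix $k\ge2$ and a large integer $\lambda_0=\lambda_0(k)$. Constants may depend on $k$. Let $f=\sum_{n\le x}a_nz^{(n)}$ with $\|f\|_\infty\le1$.

Consider first the $n$ with fewer than $k$ prime factors above $e^{\lambda_0}$. There are $(\log x)^{O(1)}$ choices for the number of these factors and for the remaining part of $n$. Each choice defines a contractive projection. By the Bohnenblust--Hille and H\"older inequalities, these $n$ contribute $\ll x^{(k-1)/(2k)}(\log x)^{O(1)}$, which is negligible.

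Every other $n$ has a \emph{level}, namely the integer $\lambda\ge\lambda_0$ for which its $k$-th largest prime factor lies in $(e^\lambda,e^{\lambda+1}]$. Fix $\lambda$. In $f$, replace $z_p$ by $(z_p+w_p)/2$ for $p$ in this interval, and by $w_p$ for larger $p$. The part of degree $k$ in $w$ is $\sum_b\varphi_b(z)w^{(b)}$, where $b$ runs over products of $k$ primes above $e^\lambda$. It is bounded by $1$. So $\|\varphi_b\|_\infty\le1$, and the Bohnenblust--Hille inequality in $w$, integrated over $z$, gives
\begin{equation}\label{rows}
\sum_b\|\varphi_b\|_r^r\ll1 .
\end{equation}
The polynomial $\varphi_b$ has length at most $x/b$. If all prime factors of $n$ are at most $e^{\lambda+1}$, then its $n$-th coefficient $c_{b,n}$ satisfies $|c_{b,n}|\ge2^{-k-\omega(n)}|a_{bn}|$. Hence
\[
\sum_{n\text{ of level }\lambda}|a_n|\le2^k\sum_b\sum_n2^{\omega(n)}|c_{b,n}| .
\]
The exponent conjugate to $r$ is $r'=2k/(k-1)$. Since $e^\lambda/\lambda=e^{\alpha\lambda}$, the prime number theorem gives
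\begin{equation}\label{dual}
\Big(\sum_bb^{-\alpha r'/2}\Big)^{1/r'}\le\Big(\sum_{p>e^\lambda}p^{-\alpha k/(k-1)}\Big)^{(k-1)/2}\ll e^{-\alpha\lambda/2}.
\end{equation}

At most $e^{2k\lambda}$ values of $b$ have all their prime factors below $e^{2\lambda}$. By Lemma~\ref{row}, \eqref{rows}, \eqref{dual} and H\"older's inequality, they contribute
\[
\ll\lambda^{2/k}\big(x^\alpha Z_\lambda e^{-\alpha\lambda}/\sigma\big)^{1/2}.
\]
For the other $b$, we use \eqref{weissler} in all variables, together with the Cauchy--Schwarz inequality. This bounds the inner sum by $e^{Cu}(x/b)^{\alpha/2}\|\varphi_b\|_r$. Restricted to these $b$, the estimate \eqref{dual} improves by a factor $e^{-c\lambda}$. Since $u=o(\lambda)$, they contribute less than the first group.

By \eqref{size} and \eqref{saddle}, the sum over all levels is
\[
\ll\Theta(x)\sum_{\lambda\ge\lambda_0}\lambda^{1/4+2/k}\exp\Big(-\frac{(\lambda-\ell)^2}{8\max(\lambda,\ell)}\Big)\ll\Theta(x)\,\ell^{3/4+2/k}.
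\]
Since $\ell=(\log x)^{1/2+o(1)}$ and $k$ is arbitrary, the estimate follows.
\end{proof}

\begin{proof}[Proof of the estimate for random signs in Theorem~\ref{main}]
This is a variant of an argument of Hal\'asz (see \cite{LW}). Let $f_p$ be the part of $\sum\pm a_nz^{(n)}$ with largest prime factor $p$, and let $A_p=\|f_p\|_2$. Choose $z_2,z_3,z_5,\dots$ in turn on the circle, so that $z_p$ maximizes $\re f_p$.

The function $\re f_p$ has mean zero in $z_p$, so its maximum is at least half the mean of $|\re f_p|$. The signs in $f_p$ are independent of the variables already chosen. By Khinchine's inequality, the average of $|\re f_p|$ over these signs is
\[
\gg\Big(\sum(\re a_nz^{(n)})^2\Big)^{1/2}\ge A_p^{-1}\sum(\re a_nz^{(n)})^2 ,
\]
and the right side has mean $A_p/2$ in $z_p$. So the expected supremum is $\gg|a_1|+\sum_pA_p$.

By the Cauchy--Schwarz inequality, $S_{\rm rad}(x)^2\ll\max_pN_p$, where $N_p$ counts the $n\le x$ with largest prime factor $p$. For bounded $p$ we have $N_p\le(\log x)^{O(1)}$. Otherwise take $\lambda=\log p$. Lemma~\ref{count}(2), \eqref{size} and \eqref{saddle} give
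\[
N_p\ll\frac{(x/p)^\alpha Z_\lambda}\sigma\ll\Big(\frac{\ell}{\log\ell}\Big)^{1/2}\Theta(x)^2\le(\log x)^{1/4}\Theta(x)^2 .\qedhere
\]
\end{proof}

\section{Dirichlet-Bohr radii}\label{radii}
\noindent A loss of $C^m$ in degree $m$ changes a Bohr radius only by a constant factor. At this precision random signs do suffice, and they suffice for every index set. This section is independent of the previous one.

\subsection{Reduction to counting}
For $J\subset\mathbb N$, let $J[m]=\{n\in J:\Omega(n)=m\}$. Let $d_m(J)\in[1,\infty]$ be the least number $d\ge1$ such that, for every finite set $A$ of primes, at most $d|A|$ elements of $J[m]$ are composed of primes in $A$. Densities of this type underlie Blei's combinatorial dimension \cite{Bl}, where the degree is fixed. What we need is uniformity in $m$.

\begin{theorem}\label{all}
With universal constants, for every $J\subset\mathbb N$,
\[
L(J)\asymp\inf_{m\ge1}d_m(J)^{-1/(2m)} .
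\]
In particular, $L(J)>0$ if and only if $d_m(J)\le C^m$ for some $C$ and all $m$. Moreover, $L(J\cup J')\asymp\min(L(J),L(J'))$.
\end{theorem}

\begin{proof}
Let $S_m\ge1$ be the Sidon constant of $J[m]$, and write $d=d_m(J)$. By \cite[Proposition~3.2]{CDGMS},
\[
\tfrac13\inf_mS_m^{-1/m}\le L(J)\le\inf_mS_m^{-1/m}.
\]
So it is enough to prove that
\[
c\sqrt{d/\log(m+1)}\le S_m\le em2^{m/2}\sqrt d .
\]

Let $F\subset J[m]$ be composed of primes in $A$. The Kahane--Salem--Zygmund inequality \cite[Chapter~6]{Ka} gives signs with
\[
\Big\|\sum_{n\in F}\pm z^{(n)}\Big\|_\infty\ll\sqrt{|A||F|\log(m+1)}.
\]
This proves the lower bound.

For the upper bound, let $d<\infty$, and let $f=\sum a_nz^{(n)}$ be a polynomial supported on $J[m]$ with $\|f\|_\infty\le1$. Any $k$ elements of its support involve at least $k/d$ primes. By Hall's marriage theorem, we can assign to each $n$ one of its prime factors so that no prime is used more than $\lceil d\rceil\le2d$ times. The Cauchy--Schwarz inequality and \eqref{weissler} give
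\[
\sum|a_n|\le\sqrt{2d}\sum_p\|\partial_pf\|_2\le2^{m/2}\sqrt d\,\sum_p\|\partial_pf\|_1 .
\]
Cauchy's estimate for $\zeta\mapsto f((1-\frac1m)z+\frac\zeta mw)$ shows that $\sum_p|\partial_pf|\le em$ on the torus.
\end{proof}

\subsection{An example}
The main theorem of \cite{CDGMS} now reduces to a count.

\begin{example}
Let $J=[1,x]$. Sorting the integers by their largest prime factor gives
\[
d_m(J)\le\max_p\min(x/p,p^{m-1})\le x^{(m-1)/m}.
\]
So $d_m(J)^{1/(2m)}\le x^{1/9}$ for $m\ne2$. In the same way $d_2(J)\le\pi(\sqrt x)$, while $A=\{p\le\sqrt x\}$ gives $d_2(J)\ge\pi(\sqrt x)/2$. Hence
\[
L(J)\asymp\pi(\sqrt x)^{-1/4}\asymp(\log x)^{1/4}x^{-1/8}.
\]
\end{example}

\end{document}
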